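\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\aaa}{\mathtt{a}}
\newcommand{\www}{\mathtt{w}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\uuu}{\mathbf{u}}
\newcommand{\vvv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\diml}{dim_L}
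\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-conformal attractors and translations]{Dimension of non-conformal attractors for almost every translation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when Falconer's theorem on almost all translates extends to non-linear, non-conformal iterated function systems with Lipschitz constants below $1/2$. For real-analytic planar maps, the Hausdorff and Minkowski dimensions of the attractor are given by the subadditive pressure for almost every translation. No separation, domination, or irreducibility is assumed. The same statement is false for $C^\infty$ planar maps, and false for polynomial maps in every higher dimension. The part of the theorem which asserts positive Lebesgue measure holds for all $C^1$ systems in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

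By Hutchinson \cite{Hut}, finitely many contractions $F_1,\ldots,F_N$ of $\R^d$, called an \emph{iterated function system}, determine a unique non-empty compact \emph{attractor} $X=\bigcup_iF_i(X)$. A particular attractor can be small for accidental reasons, so a central aim of the theory is a dimension formula for typical systems. The classical meaning of ``typical'' is to fix the maps and translate them independently of each other.

For conformal maps, such a formula is provided by the transversality method of Pollicott and Simon \cite{PS}; see Simon, Solomyak, and Urba\'nski \cite{SSU}. For affine maps it is the theorem of Falconer \cite{F88}, with the norm bound $1/2$ due to Solomyak \cite{Sol}: for almost every translation, the dimension is $\min\{d,s_0\}$, where $s_0$ is the root of the subadditive pressure. Jordan, Pollicott, and Simon \cite{JPS} showed that the attractor almost surely has positive Lebesgue measure if $s_0>d$. These theorems assume nothing about the invertible linear parts except the norm bound. Under algebraic and separation hypotheses, the dimension is now known also for individual affine systems; see \cite{Hoc,BHR,HR,LPZ}.

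For maps which are neither conformal nor affine, the root of the pressure is still an upper bound, by the work of Falconer \cite{F94}, Zhang \cite{Zha}, and Feng and Simon \cite{FS1}. Feng and Simon \cite{FS2} extended Falconer's theorem to conformal systems, to dominated triangular systems with a common strong stable direction, and to products of these. B\'ar\'any and K\"aenm\"aki \cite{BK} treated planar triangular systems with a common weak stable direction, under sign or smallness conditions on the second derivatives. Recently, Li, Pan, Tong, and Xu \cite{LPTX} proved the formula for strongly separated planar systems which are dominated and weakly irreducible, and for a residual set of strongly separated planar systems. These results leave open whether Falconer's theorem holds for an arbitrary non-linear system. The difficulty is that the strong stable foliations depend on the translations, and may move in step with the points that one hopes to separate.

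This paper answers that question. For systems with Lipschitz constants below $1/2$, we prove the following.
\begin{itemize}
\item The dimension formula holds almost everywhere for \emph{every real-analytic planar system}. This is our main result, Theorem~\ref{thm:main}.
\item It fails almost everywhere for a pair of cubic polynomial maps of $\R^d$ whenever $d\ge3$, and it fails on an open set of translations for some $C^\infty$ systems whenever $d\ge2$; see Theorems~\ref{thm:ex1} and \ref{thm:ex2}.
\item For \emph{every $C^1$ system in every dimension}, almost every translate with $s_0>d$ has an attractor of positive Lebesgue measure; see Theorem~\ref{thm:leb}.
\end{itemize}
Thus Falconer's dimension formula is valid for all analytic systems exactly when $d\le2$, and for all smooth systems exactly when $d=1$. Our dimension formula concerns attractors; we do not prove its counterpart for invariant measures.

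The proof of the main theorem uses the translations in two ways. A volume estimate first shows that overlaps are almost surely harmless. Hochman's inverse theorem then gives the formula unless the strong stable foliations form an invariant family with at most two members. Finally, by varying the translations, we show that in the analytic case such a family must consist of foliations by parallel lines.

\subsection{Dimension estimates}
Let $U\subset\R^d$ be bounded, open, and convex, and let $N\ge2$. Throughout the paper, we assume that
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} each $F_i$, $i\in\{1,\ldots,N\}$, is a $C^1$ diffeomorphism of a neighbourhood of $\overline U$ onto its image,
\item\label{G2} there is $\rho<1/2$ such that $\|DF_i(x)\|\le\rho$ for all $x\in\overline U$ and all $i$.
\end{enumerate}
The parameter space is $T=T_1\times\cdots\times T_N$, where $T_i=\{t_i\in\R^d:F_i(\overline U)+t_i\subset U\}$. It is bounded, open, and convex, and ``almost every $\ttt$'' refers to the Lebesgue measure $\LL^{dN}$ on it. For $\ttt\in T$, write $F_i^\ttt=F_i+t_i$ and let $X_\ttt$ be the attractor of these maps.

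Let $\Sigma=\{1,\ldots,N\}^\N$, let $\sigma$ be the left shift, and let $\Sigma_*$ be the set of finite words. We write $|\iii|$ for the length of a word, $\iii|_n$ for its prefix of length $n$, $\iii\wedge\jjj$ for the longest common prefix, and $[\iii]$ for a cylinder. Put $F_\iii^\ttt=F_{i_1}^\ttt\circ\cdots\circ F_{i_n}^\ttt$ and let $\pi_\ttt(\iii)=\lim_nF^\ttt_{\iii|_n}(x)$ be the canonical projection. For $\iii\in\Sigma$, we interpret $F_\iii^\ttt(x)$ as $\pi_\ttt(\iii)$. The letters $C$ and $c$ denote positive constants which may change from line to line.

Let $\alpha_1(A)\ge\cdots\ge\alpha_d(A)$ be the singular values of a matrix $A$. Put $\varphi^s(A)=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}$ with $k=\lfloor s\rfloor$ if $0\le s<d$, and $\varphi^s(A)=|\det A|^{s/d}$ if $s\ge d$. The \emph{subadditive pressure}
\[
P_\ttt(s)=\lim_{n\to\infty}\frac1n\log\sum_{|\iii|=n}\max_{x\in X_\ttt}\varphi^s(DF_\iii^\ttt(x))
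\]
has a unique root $s_0(\ttt)>0$. An ergodic measure $\mu$ on $\Sigma$ has entropy $h(\mu)$ and Lyapunov exponents
\[
\chi_j(\mu,\ttt)=-\lim_{n\to\infty}\frac1n\int\log\alpha_j(DF^\ttt_{\iii|_n}(\pi_\ttt(\sigma^n\iii)))\dd\mu(\iii).
\]
Write $\Lambda(\mu,\ttt)=\chi_1+\cdots+\chi_d$. The \emph{Lyapunov dimension} $\diml(\mu,\ttt)$ is the solution $s$ of $h(\mu)=\chi_1+\cdots+\chi_k+(s-k)\chi_{k+1}$ with $k=\lfloor s\rfloor$ if $h(\mu)<\Lambda$, and is $d\,h(\mu)/\Lambda$ otherwise. By \cite[Theorem~1.1]{FS1} and \cite[Section~2]{FS2}, for every $\ttt\in T$,
\begin{equation}\label{eq:FS}
\udimm(X_\ttt)\le s_0(\ttt)=\max\{\diml(\mu,\ttt):\mu\text{ is ergodic}\},
\end{equation}
where $\udimm$ is the upper Minkowski dimension. The question is whether
\begin{equation}\label{eq:formula}
\dimh(X_\ttt)=\udimm(X_\ttt)=\min\{d,s_0(\ttt)\}
\end{equation}
for almost every $\ttt$, where $\dimh$ is the Hausdorff dimension.

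\subsection{Two concrete examples}
In the first example, the attractor lies in a plane which moves with the parameter, and the weakest contraction is normal to that plane.

\begin{theorem}\label{thm:ex1}
Let $d\ge3$, let $U$ be the unit ball, and let $N=2$ with
\[
F_1(x)=F_2(x)=\frac13\Bigl(1-\frac{|x|^2}{6}\Bigr)x.
\]
Then \ref{G1} and \ref{G2} hold, and $\udimm(X_\ttt)<s_0(\ttt)<1$ for every $\ttt=(t_1,t_2)\in T$ with $t_1$ and $t_2$ linearly independent.
\end{theorem}

For smooth maps, the formula can fail already in the plane, and by a wide margin.

\begin{theorem}\label{thm:ex2}
Let $d\ge2$, $0<s<1$, and $\eps>0$. There are $C^\infty$ maps $F_i(x,y)=(f_i(x),a_i(x)y)$ of $\R\times\R^{d-1}$ satisfying \ref{G1} and \ref{G2} such that, for every $\ttt$ in a non-empty open subset of $T$, the sets $F_i^\ttt(X_\ttt)$ are pairwise disjoint,
\[
s_0(\ttt)=d-1+s,\qquad\text{and}\qquad\udimm(X_\ttt)\le s+\eps.
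\]
\end{theorem}

By Theorem~\ref{thm:leb} below, the loss cannot exceed $d-1$ on a set of positive measure. When $d=2$, the system we construct satisfies, after rescaling $y$, all the hypotheses of \cite[Theorems~1.1 and 1.2]{BK} except the conditions on second derivatives, labelled (A2) and (B2) there. So those conditions cannot simply be dropped for smooth maps. For analytic maps, Theorem~\ref{thm:main} shows that the conclusions about attractors hold without them.

\section{Transversality and overlaps}

In this section, $d$ is arbitrary and the maps are only $C^1$. The usual transversality argument estimates the measure of Euclidean balls, whose preimages under a long non-linear composition are hard to control. We use the sets $F_\iii^\ttt(U)$ instead. A common prefix then contributes nothing but a Jacobian.

\begin{theorem}\label{thm:leb}
Suppose that \ref{G1} and \ref{G2} hold. If $\mu$ is ergodic, then $(\pi_\ttt)_*\mu\ll\LL^d$ for almost every $\ttt$ with $h(\mu)>\Lambda(\mu,\ttt)$. Furthermore, $\LL^d(X_\ttt)>0$ for almost every $\ttt$ with $s_0(\ttt)>d$, and
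\[
\dimh(X_\ttt)\ge\min\{d,s_0(\ttt)\}-(d-1)
\]
for almost every $\ttt$.
\end{theorem}

For $d=1$, the last claim is the known formula \eqref{eq:formula}. For $\jjj\in\Sigma_*$, let $g_\jjj^\ttt$ be the density of $(F_\jjj^\ttt)_*(\LL^d|_U)$. That is, $g_\jjj^\ttt(F_\jjj^\ttt(y))=|\det DF_\jjj^\ttt(y)|^{-1}$ for $y\in U$, and $g_\jjj^\ttt=0$ outside $F_\jjj^\ttt(U)$. The first half of the next lemma is the standard estimate going back to \cite{F88,Sol}.

\begin{lemma}\label{lem:trans}
There is $C$ with the following property. If $\iii,\jjj$ are non-empty words, finite or infinite, with $i_1\ne j_1$, then
\[
\LL^{dN}(\{\ttt\in T:F_\iii^\ttt(x)-F_\jjj^\ttt(y)\in A\})\le C\LL^d(A)
\]
for all $x,y\in\overline U$ and all Borel sets $A$. If $\jjj$ is finite, then $\int_Tg_\jjj^\ttt(F_\iii^\ttt(x))\dd\ttt\le C$.
\end{lemma}

\begin{proof}
For $a\in\{i_1,j_1\}$, the derivative of $F_\iii^\ttt(x)-F_\jjj^\ttt(y)$ with respect to $t_a$ differs from $\pm I$ by at most $S_a=\sum_{k\ge2}\rho^{k-1}(1_{i_k=a}+1_{j_k=a})$. Since $S_{i_1}+S_{j_1}\le2\rho/(1-\rho)$, one of the two symbols has $S_a\le\rho/(1-\rho)<1$. As $T_a$ is convex, the difference is an injective function of $t_a$ whose Jacobian is bounded away from zero. Fubini's theorem gives the first claim. The second follows from the first by Fatou's lemma and Fubini's theorem, because
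\[
g_\jjj^\ttt(z)\le\liminf_{r\downarrow0}\frac{\LL^d(\{y\in U:|F_\jjj^\ttt(y)-z|<r\})}{\LL^d(B(0,r))}
\]
for every $z$.
\end{proof}

We also use an elementary fact, proved by lifting radial segments. If $B(x,r)\subset U$ and $\alpha_d(DF_\kkk^\ttt)\ge\beta$ on $B(x,r)$, then
\begin{equation}\label{eq:ball}
F_\kkk^\ttt(B(x,r))\supset B(F_\kkk^\ttt(x),\beta r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:leb}]
Fix $\ttt_0\in T$, an ergodic $\mu$, and $\eps>0$. Write $h=h(\mu)$ and $\Lambda=\Lambda(\mu,\ttt_0)$. We have $|F_\kkk^\ttt(x)-F_\kkk^{\ttt_0}(y)|\le\rho^{|\kkk|}|x-y|+2|\ttt-\ttt_0|$, and $\log|\det DF_i|$ is uniformly continuous. Hence there is a ball $\Omega$ around $\ttt_0$, with closure in $T$, such that
\[
\bigl|\log|\det DF_\kkk^\ttt(x)|-\log|\det DF_\kkk^{\ttt_0}(y)|\bigr|\le\eps|\kkk|+C
\]
for all $\kkk\in\Sigma_*$, $x,y\in\overline U$, and $\ttt\in\Omega$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, $\mu$-almost all of $\Sigma$ is covered by countably many sets $G$ of positive measure, each with its own constant $C$, such that
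\[
\mu([\iii|_n])\le Ce^{-n(h-\eps)}\qquad\text{and}\qquad|\det DF_{\iii|_n}^\ttt(x)|\ge C^{-1}e^{-n(\Lambda+2\eps)}
\]
for all $\iii\in G$, $n\in\N$, $x\in\overline U$, and $\ttt\in\Omega$. Let $\nu=\mu|_G$ and $g_n^\ttt=\sum_{|\iii|=n}\nu([\iii])g_\iii^\ttt$. By injectivity,
\[
\int g_{\kkk\iii}^\ttt\,g_{\kkk\jjj}^\ttt\dd\LL^d=\int_U\frac{g_\jjj^\ttt(F_\iii^\ttt(x))}{|\det DF_\kkk^\ttt(F_\iii^\ttt(x))|}\dd x.
\]
Grouping pairs of words by their common prefix and applying Lemma~\ref{lem:trans}, we get
\[
\int_\Omega\|g_n^\ttt\|_2^2\dd\ttt\le C\sum_{\kkk\in\Sigma_*}\nu([\kkk])^2e^{|\kkk|(\Lambda+2\eps)}\le C\sum_{m=0}^\infty e^{-m(h-\Lambda-3\eps)}.
\]
If $h>\Lambda+3\eps$, then Fatou's lemma gives $\liminf_n\|g_n^\ttt\|_2<\infty$ for almost every $\ttt\in\Omega$. Since $g_n^\ttt\LL^d$ converges weakly to $\LL^d(U)(\pi_\ttt)_*\nu$, this limit has an $L^2$ density. Summing over the sets $G$, we conclude that $(\pi_\ttt)_*\mu\ll\LL^d$ for almost every $\ttt\in\Omega$.

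Next, $\alpha_d\ge|\det|$ for contracting matrices. So \eqref{eq:ball} gives $|F_\kkk^\ttt(x)-F_\kkk^\ttt(y)|\ge ce^{-|\kkk|(\Lambda+2\eps)}|x-y|$ for $x,y\in X_\ttt$ whenever $[\kkk]$ meets $G$. If $0<s<1$ and $s(\Lambda+2\eps)<h-\eps$, then Lemma~\ref{lem:trans} yields
\[
\int_\Omega\iint\frac{\dd\nu(\iii)\dd\nu(\jjj)}{|\pi_\ttt(\iii)-\pi_\ttt(\jjj)|^s}\dd\ttt\le C\sum_{\kkk\in\Sigma_*}\nu([\kkk])^2e^{s|\kkk|(\Lambda+2\eps)}<\infty.
\]
Thus $\dimh(X_\ttt)\ge s$ for almost every $\ttt\in\Omega$.

For the claims about attractors, let $\mu$ attain the maximum in \eqref{eq:FS} at $\ttt_0$. Then $s_0(\ttt_0)>d$ implies $h>\Lambda$, and $s_0(\ttt_0)>d-1+s$ implies $h>s\Lambda$. All the claims follow by taking $\eps$ small and $s$ rational, and covering the relevant set of parameters by countably many of the balls $\Omega$.
\end{proof}

The same estimate controls overlaps when the volume is contracted. A \emph{subsystem} is a finite set $\WW\subset\Sigma_*$ of $M\ge2$ words, none of which is a prefix of another. We regard $\WW$ as a new alphabet. Finite words over it are denoted by $\uuu,\vvv$ and infinite ones by $\omega,\tau$, and their lengths, prefixes, and shifts refer to this alphabet. Let $\PP$ be the uniform Bernoulli measure on $\WW^\N\subset\Sigma$. We call $\WW$ \emph{thin} at $\ttt$ if $M|\det DF_\www^\ttt(x)|<1$ for all $\www\in\WW$ and $x\in\overline U$. The following lemma may be compared with \cite[Proposition~3.3]{BK}, and with the separation property obtained for conformal systems in \cite{BSS}.

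\begin{lemma}\label{lem:sep}
For almost every $\ttt$, the following holds for every subsystem $\WW$ which is thin at $\ttt$. For $\PP$-almost every $\omega$, every $\eta>0$, and all large $n$,
\[
\uuu\in\WW^n\text{ and }\pi_\ttt(\omega)\in F_\uuu^\ttt(U)\quad\Longrightarrow\quad|\uuu\wedge\omega|\ge(1-\eta)n.
\]
\end{lemma}

\begin{proof}
It suffices to fix $\WW$, $\eta$, and $\beta<1$, and to work in the set $\Omega$ of parameters for which $M|\det DF_\www^\ttt|\le\beta$ on $\overline U$ for all $\www\in\WW$. Suppose that $\omega$ and $\vvv\in\WW^l$ have different first letters. In the original alphabet, $\omega=\kkk\iii$ and $\vvv=\kkk\jjj$, where $i_1\ne j_1$ and $|\kkk|$ is bounded. If $\ttt\in\Omega$ and $\pi_\ttt(\omega)\in F_\vvv^\ttt(U)$, then $g_\jjj^\ttt(\pi_\ttt(\iii))\ge c(M/\beta)^l$. By Lemma~\ref{lem:trans} and Markov's inequality, the set $Z_l$ of pairs $(\ttt,\omega)$ for which this happens for some such $\vvv$ has measure at most $C\beta^l$.

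If the asserted implication fails at $n$, then $(\ttt,\sigma^k\omega)\in Z_{n-k}$ for some $k<(1-\eta)n$. These pairs have measure at most $Cn\beta^{\eta n}$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Main theorem}

In this section and the next, $d=2$ and the maps are at least $C^2$. A line means a line through the origin. The pull-back of a line field $E$ by a map $G$ is $G^*E(x)=DG(x)^{-1}E(G(x))$.

A non-empty word $\www\in\Sigma_*$ is \emph{proximal} at $\ttt$ if the eigenvalues of the derivative of $F_\www^\ttt$ at its fixed point $p$ have different moduli. Let $\lambda$ be the eigenvalue of larger modulus and $e$ its eigenline. By Lemma~\ref{lem:Q} below,
\[
Q(x)=\lim_{m\to\infty}\lambda^{-m}DF^\ttt_{\www^m}(x)
\]
exists and has rank one. Its kernel $E^\www(x)$ is the \emph{strong stable field} of $\www$. For $\aaa\in\Sigma_*$, put $E_\aaa^\www=(F_\aaa^\ttt)^*E^\www$. We say that $\www$ is \emph{exceptional} at $\ttt$ if it is proximal and $E_\aaa^\www(p)\in\{E^\www(p),e\}$ for every $\aaa\in\Sigma_*$.

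\begin{theorem}\label{thm:main}
Suppose that $d=2$ and that \ref{G1} and \ref{G2} hold. If the maps $F_i$ are real-analytic, then
\[
\dimh(X_\ttt)=\udimm(X_\ttt)=\min\{2,s_0(\ttt)\}
\]
for $\LL^{2N}$-almost every $\ttt\in T$. If the maps are only $C^2$, then the same holds for almost every $\ttt$ at which no word is exceptional.
\end{theorem}

The next lemma justifies the definitions and shows that exceptional words are a form of reducibility.

\begin{lemma}\label{lem:Q}
Let $\www$ be proximal at $\ttt$.
\begin{enumerate}[label=(\roman*)]
\item The limit $Q$ is uniform on $\overline U$, the image of $Q(x)$ is $e$, and $E^\www$ is continuous and $F_\www^\ttt$-invariant. If the maps are analytic, then $E^\www$ is analytic in $(\ttt,x)$.
\item If $\www$ is exceptional, then $\EE(x)=\{E_\aaa^\www(x):\aaa\in\Sigma_*\}$ has at most two elements for every $x\in X_\ttt$.
\end{enumerate}
\end{lemma}

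\begin{proof}
Let $G=F_\www^\ttt$ and $A=\lambda^{-1}DG(p)$. Then $A$ has norm one in a suitable norm, and $A^k$ converges to a projection $A_\infty$ onto $e$. Since $\lambda^{-1}DG(G^k(x))=A+O(\rho^k|x-p|)$, the matrices $Q_m=\lambda^{-m}DG^m(x)$ are uniformly bounded and satisfy $Q_{m+k}=(A^k+O(\rho^m|x-p|))Q_m$. Hence they converge uniformly, $Q=A_\infty Q$, and $Q(x)=A_\infty+O(|x-p|)$. The identity $Q(x)=\lambda^{-m}Q(G^m(x))DG^m(x)$ shows that $Q$ never vanishes and that its kernel is invariant. In the analytic case, the estimates hold in a complex neighbourhood of $(\ttt,p)$, and the same identity spreads the analyticity to $U$.

For (ii), note that $DF_\iii^\ttt(p)^{-1}\EE(F_\iii^\ttt(p))\subset\EE(p)$. So $\#\EE\le2$ at the points $F_\iii^\ttt(p)$. These are dense in $X_\ttt$, and the set where $\#\EE\ge3$ is open.
\end{proof}

\subsection{Components of the proof}
We need four notions for a subsystem $\WW$ at a parameter $\ttt$.
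\begin{itemize}
\item It has \emph{rates} $0<b\le a_-\le a_+<1$ if there is an open ball $B$ with $\overline B\subset U$ such that $F_\www^\ttt(\overline B)\subset B$ for all $\www\in\WW$, and
\[
C^{-1}a_-^k\le\alpha_1(DF_\uuu^\ttt(x))\le Ca_+^k,\qquad\alpha_2(DF_\uuu^\ttt(x))\ge C^{-1}b^k
\]
for all $k$, $\uuu\in\WW^k$, and $x\in\overline B$.
\item It is \emph{dominated} if, in addition, there is a basis of $\R^2$ in which each matrix $DF_\www^\ttt(x)$, $\www\in\WW$, $x\in\overline B$, has four non-zero entries of the same sign. All its words are then proximal, by the Perron--Frobenius theorem.
\item A dominated subsystem is \emph{twisted} if $E_{\www'}^\www(x)\ne E^\www(x)$ for some $\www,\www'\in\WW$ and $x\in\pi_\ttt(\WW^\N)$.
\item A dominated subsystem is \emph{flat} if the maps $F_i$ are not all affine and, for some $\www\in\WW$, the field $E^\www$ is constant and belongs to a constant web.
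\end{itemize}
Here a \emph{constant web} is a set $\EE$ of one or two lines such that $DF_i(x)\EE=\EE$ for all $i$ and $x\in\overline U$. If some $F_i$ is not affine, then there are only finitely many constant webs. Indeed, $DF_i(x)^{-1}DF_i(x')$ is then non-scalar for some $x,x'$, and it fixes each line of each constant web because $U$ is connected.

Theorem~\ref{thm:main} follows from three propositions.

\begin{proposition}\label{prop:1}
Fix $\ttt\in T$ and an ergodic $\mu$ with $h(\mu)>0$, and let $h'=\min\{h(\mu),\chi_1+\chi_2\}$. For every small $\eps>0$, there are $n\in\N$ and a thin subsystem with $M\ge e^{n(h'-\eps)}$ and rates
\[
a_\pm=e^{-n(\chi_1\mp\eps)},\qquad b=e^{-n(\chi_2+\eps)}.
\]
If $\chi_1<\chi_2$, then it can be chosen dominated, and either twisted or containing an exceptional word.
\end{proposition}

\begin{proposition}\label{prop:2}
For almost every $\ttt$, the following holds. If $\WW$ is a thin subsystem with rates $b,a_-,a_+$, then $\dimh(X_\ttt)\ge\log M/\log(1/b)$. If it is also twisted or flat, then
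\[
\dimh(X_\ttt)\ge\frac{\log M}{\log(1/b)}+\min\Bigl\{1,\frac{\log M}{\log(1/a_-)}\Bigr\}\Bigl(\frac{\log a_+}{\log a_-}-\frac{\log a_+}{\log b}\Bigr).
\]
\end{proposition}

\begin{proposition}\label{prop:3}
Suppose that the maps $F_i$ are analytic and not all affine. Then, for almost every $\ttt$ and every word $\www$ exceptional at $\ttt$, the fields $E_\aaa^\www$ are constant and form a constant web.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If all the maps are affine, this is the theorem of Falconer and Solomyak \cite{F88,Sol}, so assume that they are not. Fix $\ttt$ satisfying the conclusion of Proposition~\ref{prop:2} and, in the analytic case, that of Proposition~\ref{prop:3}. In the $C^2$ case, assume that no word is exceptional at $\ttt$. By \eqref{eq:FS}, only the lower bound is needed, and there is an ergodic $\mu$ with $\diml(\mu,\ttt)=s_0(\ttt)>0$. Apply Proposition~\ref{prop:1} to $\mu$. If $\chi_1<\chi_2$, the resulting subsystem is twisted or flat. Whether or not $\chi_1=\chi_2$, letting $\eps\to0$ in Proposition~\ref{prop:2} gives
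\[
\dimh(X_\ttt)\ge\frac{h'}{\chi_2}+\min\Bigl\{1,\frac{h'}{\chi_1}\Bigr\}\Bigl(1-\frac{\chi_1}{\chi_2}\Bigr)=\min\{2,s_0(\ttt)\}.\qedhere
\]
\end{proof}

\section{Proofs of the propositions}

In the first two subsections, we usually omit $\ttt$ from $F_\iii^\ttt$ and $\pi_\ttt$.

\subsection{Construction of subsystems}
The first half of the following proof is a version of Katok's horseshoe construction; compare \cite{KM,FSh,CPZ,LPTX}. We write $e^{a\pm\eps}$ for a number in $[e^{a-\eps},e^{a+\eps}]$.

\begin{proof}[Proof of Proposition~\ref{prop:1}]
It suffices to prove the claim with a fixed multiple of $\eps$ in place of $\eps$. Take $\eps$ small compared with $h'$ and $\chi_1$, and with $\chi_2-\chi_1$ if this is positive, and such that $e^{2\eps}\rho<1$.

Extend $\mu$ to two-sided sequences. Put $x(\iii)=\pi(i_1i_2\cdots)$ and $A(\iii)=DF_{i_0}(x(\iii))$. This is a cocycle over $\sigma^{-1}$ with exponents $-\chi_1$ and $-\chi_2$. The Oseledets--Pesin reduction \cite[Theorem~S.2.10 and Lemma~S.2.12]{KM} gives measurable matrices $\Gamma(\iii)$ and a function $R\ge\|\Gamma^{\pm1}\|$, with $R(\sigma^{-1}\iii)\le e^\eps R(\iii)$, such that
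\[
\Delta(\iii)=\Gamma(\sigma^{-1}\iii)^{-1}A(\iii)\Gamma(\iii)
\]
has the following form. If $\chi_1=\chi_2$, its singular values are $e^{-\chi_1\pm\eps}$. Otherwise it is diagonal, with entries of moduli $e^{-\chi_1\pm\eps}$ and $e^{-\chi_2\pm\eps}$.

Choose $R_0$ so that, on a set of positive measure, $R\le R_0$ and $\mu([i_{-n+1}\cdots i_0])\le R_0e^{-n(h(\mu)-\eps)}$ for all $n$. For small $\delta>0$, take a subset $G$ of positive measure on which $x(\iii)$ and $\Gamma(\iii)$ are within $\delta$ of their values $x_0$ and $\Gamma_0$ at one point of $G$. Let $B=B(x_0,2\delta)$. For infinitely many $n$, the set $G\cap\sigma^nG$ has measure at least $\mu(G)^2/2$. For large such $n$, its elements give at least $e^{n(h(\mu)-2\eps)}$ different words $\www=i_{-n+1}\cdots i_0$. Let $\WW$ consist of $M=\lceil e^{n(h'-5\eps)}\rceil$ of them.

For $x\in\overline B$, the point $F_{i_{-k+1}\cdots i_0}(x)$ is within $3\delta\rho^k$ of $x(\sigma^{-k}\iii)$. Hence $F_\www(\overline B)\subset B$. Since $e^{2\eps}\rho<1$, it also follows that $\Gamma_0^{-1}DF_\www(x)\Gamma_0$ is a product of $n$ factors, each within $C\delta$ of some $\Delta(\sigma^{-k}\iii)$, with $C$ independent of $\delta$ and $n$. For small $\delta$, each factor has determinant of modulus $e^{-\chi_1-\chi_2\pm3\eps}$. By the bounded distortion of the determinant, for large $n$,
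\begin{equation}\label{eq:thin}
M\max_{\www\in\WW}\max_{\overline U}|\det DF_\www|\le e^{-\eps n}.
\end{equation}
If $\chi_1=\chi_2$, each factor has singular values $e^{-\chi_1\pm2\eps}$, and we are done.

Suppose that $\chi_1<\chi_2$. In the basis $(1,1),(1,-1)$, each factor has non-zero entries of one sign, and column sums of modulus $e^{-\chi_1\pm2\eps}$. Bounds on column sums multiply under products of such matrices. So $\WW$ is dominated and has the required rates, the bound on $\alpha_2$ coming from the determinant.

Fix distinct $\www,\www'\in\WW$. If $\www$ is exceptional, we are done. Otherwise, let $p,\lambda,e,Q$ belong to $\www$, and choose $\aaa$ with $E_\aaa^\www(p)\notin\{E^\www(p),e\}$. Uniformly on $\overline B$,
\[
\lambda^{-2m}DF_{\www^m\aaa\www^m}(x)\to Q(F_\aaa(p))DF_\aaa(p)Q(x).
\]
The limit is a non-zero multiple of $Q(x)$, because $E_\aaa^\www(p)\ne e$. The matrix $Q(x)$ is a non-zero limit of matrices with entries of one sign, and $Q(x)=\lambda^{-2}DF_\www(p)Q(F_\www(x))DF_\www(x)$. So its entries are non-zero and of one sign. We can therefore fix $m$ so that $F_{\www^m\aaa\www^m}$ maps $\overline B$ into $B$ and its derivative has this property on $\overline B$. For large $L$, put
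\[
\WW'=\{\www^L,\ \www^m\aaa\www^{L-m}\}\cup\{\www'\vvv:\vvv\in\WW^{L-1}\}.
\]
The only possible prefix relation is between the first two words. If it held for infinitely many $L$, then $\aaa\www^\infty=\www^\infty$. Then $\aaa\www=\www\aaa$, and hence $E_\aaa^\www(p)=E^\www(p)$, contrary to the choice of $\aaa$. Thus $\WW'$ is a dominated subsystem for large $L$. It is thin by \eqref{eq:thin}. It has the required size and rates, with $nL$ in place of $n$, because $\www^m\aaa\www^m$ contributes only a bounded factor. Finally, it is twisted, since $E^{\www^L}=E^\www$ and
\[
E^\www_{\www^m\aaa\www^{L-m}}(p)=DF_\www(p)^{-(L-m)}E_\aaa^\www(p)\ne E^\www(p).\qedhere
\]
\end{proof}

\subsection{Dimension of subsystems}
Let $\WW$ be a thin subsystem with rates $b,a_-,a_+$, at a parameter for which Lemma~\ref{lem:sep} holds. That lemma and \eqref{eq:ball} give $c>0$ such that, for almost every $\omega$, every $\eta>0$, and all large $n$,
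\begin{equation}\label{eq:sep}
\omega'\in\WW^\N\text{ and }|\pi(\omega)-\pi(\omega')|\le cb^n\quad\Longrightarrow\quad|\omega\wedge\omega'|\ge(1-\eta)n.
\end{equation}
So the lower local dimension of $\pi_*\PP$ is almost everywhere at least $\log M/\log(1/b)$. This is the first claim of Proposition~\ref{prop:2}.

Assume from now on that $\WW$ is dominated, and write all derivatives in the corresponding basis. As in \cite{BK}, we project along strong stable foliations. We normalize the projections so that the maps act on their images by similarities. Fix $x_0\in B$, let $\mathbf1$ be the column vector with both entries $1$, and put
\[
\xi_\uuu(x)=\mathbf1^{\mathsf T}DF_\uuu(x),\qquad\Pi_\uuu(x)=\frac{\mathbf1^{\mathsf T}(F_\uuu(x)-F_\uuu(x_0))}{\xi_\uuu(x_0)\mathbf1}.
\]
For row vectors whose entries all have the same sign, let $\varrho(\xi,\xi')=\max_j|\log(\xi_j/\xi_j')|$. Left-infinite words over $\WW$ are denoted by $\zeta$.

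\begin{lemma}\label{lem:proj}
As $\uuu$ runs through the suffixes of $\zeta$, the functions $\Pi_\uuu$ converge in $C^1(\overline B)$ to a function $\Pi_\zeta$. There are $C$ and $\kappa<1$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The entries of $D\Pi_\zeta$ lie in $[C^{-1},C]$. If $\zeta$ and $\zeta'$ end with the same $k$ letters, then $\varrho(D\Pi_\zeta,D\Pi_{\zeta'})\le C\kappa^k$ on $\overline B$.
\item With $\lambda(\zeta,\uuu)=D(\Pi_\zeta\circ F_\uuu)(x_0)\mathbf1$, we have
\begin{equation}\label{eq:sim}
\Pi_\zeta\circ F_\uuu=\Pi_\zeta(F_\uuu(x_0))+\lambda(\zeta,\uuu)\Pi_{\zeta\uuu}.
\end{equation}
Moreover, $\lambda(\zeta,\uuu\vvv)=\lambda(\zeta,\uuu)\lambda(\zeta\uuu,\vvv)$ and $C^{-1}a_-^{|\uuu|}\le|\lambda(\zeta,\uuu)|\le Ca_+^{|\uuu|}$. For $\zeta,\zeta'$ as in (i), $\lambda(\zeta,\uuu)/\lambda(\zeta',\uuu)=1+O(\kappa^k)$.
\item If $\zeta=\cdots\www\www\uuu$ with $\www\in\WW$, then $\ker D\Pi_\zeta=E_\uuu^\www$.
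\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by a matrix with entries of one sign does not increase $\varrho$, and the logarithms of the moduli of the entries of $DF_\www$ are Lipschitz. Summing a geometric series gives $\varrho(\xi_\uuu(x),\xi_\uuu(y))\le C|x-y|$ for all $\uuu$. Our matrices also contract Hilbert's projective metric uniformly. So there is $\kappa_0<1$ such that $\xi_{\vvv\uuu'}(y)$ is within $C\kappa_0^{|\uuu'|}$ of a scalar multiple of $\xi_{\uuu'}(y)$, for all $\vvv$, $\uuu'$, and $y$.

Split $\uuu=\uuu'\uuu''$ into halves and apply this at $y=F_{\uuu''}(x_0)$. By the Lipschitz estimate, the same scalar works throughout $F_{\uuu''}(\overline B)$, with an additional error $C\rho^{|\uuu''|}$. Multiplying by $DF_{\uuu''}(x)$ and normalizing, we get $\varrho(D\Pi_{\vvv\uuu},D\Pi_\uuu)\le C\kappa^{|\uuu|}$. The two entries of $\xi_\uuu(x_0)$ have bounded ratio, so the convergence and (i) follow. The identity \eqref{eq:sim} holds by definition when $\zeta$ is a finite word, and passes to the limit. The rest of (ii) follows from it and from (i). Finally, $D\Pi_{\cdots\www\www}$ is proportional to $\mathbf1^{\mathsf T}Q$, which together with \eqref{eq:sim} gives (iii).
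\end{proof}

Below, $\zeta$, $\uuu\in\WW^n$, and $\tau,\omega\in\WW^\N$ are independent and uniformly distributed, unless they have been fixed.

\begin{lemma}\label{lem:ES}
For almost every $\ttt$, the following holds for every thin subsystem which is twisted or flat. There is $q\in\N$ such that, with probability tending to one as $n\to\infty$,
\[
|\Pi_\zeta(\pi(\uuu\tau))-\Pi_\zeta(\pi(\uuu'\tau))|>2^{-qn}\qquad\text{for all }\uuu'\in\WW^n\setminus\{\uuu\}.
\]
\end{lemma}

\begin{proof}
Suppose first that $\WW$ is twisted. By Lemma~\ref{lem:proj}(iii), there are $z\in\pi(\WW^\N)$ and $\zeta_1,\zeta_2$ such that $D\Pi_{\zeta_1}(z)$ and $D\Pi_{\zeta_2}(z)$ are linearly independent. By continuity and Lemma~\ref{lem:proj}(i), there are $k$ and a ball $B'\subset B$ around $z$ with the following property. For all $x,y\in B'$ there is $j\in\{1,2\}$ such that $|\Pi_\zeta(x)-\Pi_\zeta(y)|\ge c|x-y|$ whenever $\zeta$ and $\zeta_j$ end with the same $k$ letters. Choose $\vvv$ with $F_\vvv(\overline B)\subset B'$. Let $\mathbf z_j$ be the last $k$ letters of $\zeta_j$ followed by $\vvv$, and let $L=|\mathbf z_j|$.

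Fix $x,y\in\overline B$ and reveal $\zeta$ from the right in blocks of length $L$. Suppose that the first $i-1$ blocks form the word $\vvv'$. With probability at least $M^{-L}$, the next block is a word $\mathbf z_j$ suited to the pair $F_{\vvv\vvv'}(x),F_{\vvv\vvv'}(y)$. In that case, \eqref{eq:sim} and the bi-Lipschitz property of the maps give $|\Pi_\zeta(x)-\Pi_\zeta(y)|\ge c_1^i|x-y|$, for a constant $c_1\in(0,1)$. Hence
\[
\PP\bigl(|\Pi_\zeta(x)-\Pi_\zeta(y)|<c_1^l|x-y|\bigr)\le(1-M^{-L})^l
\]
for all $l$. By \eqref{eq:sep} with $\eta=1/2$, with probability tending to one we have $|\pi(\uuu\tau)-\pi(\uuu'\tau)|>cb^{2n}$ for all $\uuu'\ne\uuu$. The claim follows by taking $l$ to be a large multiple of $n$ and summing over $\uuu'$.

Now suppose that $\WW$ is flat and not twisted, and let $E=E^\www$ belong to the constant web $\EE$. For $\www'\in\WW$, the matrix $DF_{\www'}(x)$ fixes $E$ for $x\in\pi(\WW^\N)$, and hence, by connectedness, for all $x$. By Lemma~\ref{lem:proj}, $\ker D\Pi_\zeta\equiv E$ for all $\zeta$. Thus
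\[
|\Pi_\zeta(x)-\Pi_\zeta(y)|\ge c\,\delta(x-y),\qquad\text{where }\delta(z)=\min_{E'\in\EE}\dist(z,E').
\]
If a linear form $\ell$ has its kernel in $\EE$, then $\ell\circ DF_i(x)$ is a continuous non-zero multiple of a fixed form with kernel in $\EE$. Therefore $\delta(F_i(x)-F_i(y))\ge c\,\delta(x-y)$ on $\overline U$. Removing the common prefix and applying Lemma~\ref{lem:trans}, we get
\[
\LL^{2N}(\{\ttt\in T:\delta(\pi_\ttt(\uuu\tau)-\pi_\ttt(\uuu'\tau))\le r\})\le C^nr
\]
for all $\tau$ and all distinct $\uuu,\uuu'\in\WW^n$. Take $r=(2CM^2)^{-n}$, sum over the pairs of words, and apply the Borel--Cantelli lemma in $(\ttt,\tau)$. This proves the claim, since there are only countably many pairs $(\WW,\EE)$.
\end{proof}

We next show that exponential separation determines the entropy of the projected measures $\theta_\zeta=(\Pi_\zeta\circ\pi)_*\PP$. The argument adapts the method of Hochman \cite{Hoc} and of B\'ar\'any, Hochman, and Rapaport \cite{BHR}. For strongly separated twisted systems, the conclusion is due to Li, Pan, Tong, and Xu \cite{LPTX}, who use a different argument.

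In the rest of this subsection, logarithms are to base $2$. For a compactly supported probability measure $\theta$ on $\R$, let $H_k(\theta)$ be its entropy with respect to the dyadic intervals of length $2^{-k}$, and put $H_{k,l}=H_{k+l}-H_k$. Both are concave in $\theta$, and $0\le H_{k,l}\le l$. Translating $\theta$, or moving each point by $O(2^{-k})$, changes $H_k$ by $O(1)$. Scaling by a factor of modulus comparable to $2^{-j}$ shifts the index by $j$, up to an error $O(1)$. Also,
\begin{equation}\label{eq:tele}
\frac1l\sum_{k=k_0}^{K-1}H_{k,l}(\theta)=H_K(\theta)-H_{k_0}(\theta)+O(l).
\end{equation}

We use Hochman's inverse theorem \cite[Theorem~2.7]{Hoc} in the following form. Fix a bounded interval. For all $\eps'>0$ and $m\in\N$, there is $\delta'>0$ such that the following holds for large $l$. If $\theta$ and $\nu$ are probability measures on the interval and $H_l(\nu*\theta)<H_l(\theta)+\delta'l$, then there are disjoint $I,J\subset\{1,\ldots,l\}$ with $\#(I\cup J)>(1-\eps')l$ such that
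\begin{equation}\label{eq:inverse}
H_{k,m}(\theta)\ge(1-2\eps')m\ \text{ for }k\in I,\qquad H_{k,m}(\nu)\le2\eps'm\ \text{ for }k\in J.
\end{equation}

\begin{lemma}\label{lem:entropy}
The limit $\gamma=\lim_{l\to\infty}\Ex H_l(\theta_\zeta)/l$ exists. If the conclusion of Lemma~\ref{lem:ES} holds, then $\gamma\ge\min\{1,\log M/\log(1/a_-)\}$.
\end{lemma}

\begin{proof}
Replacing $\WW$ by a power of it, we may assume that $|\lambda(\zeta,\www)|\le1/2$ for all $\zeta$ and $\www\in\WW$.

\emph{Step 1: uniformity across scales.} Let $m_l=\inf_\zeta H_l(\theta_\zeta)$ and $\phi_l(\zeta)=H_l(\theta_\zeta)-m_l\ge0$. Fix $\zeta$, and let $n_k=n_k(\omega)$ be the first $n$ with $|\lambda(\zeta,\omega|_n)|\le2^{-k}$. By \eqref{eq:sim} and concavity,
\begin{equation}\label{eq:uniform}
H_{k,l}(\theta_\zeta)\ge m_l+\Ex\phi_l(\zeta\omega|_{n_k})-C\ge m_l-C.
\end{equation}
Every $n\le cK$ equals $n_k$ for some $k<K$. Also, if $\kappa^n\le2^{-l}$, then $\Ex\phi_l(\zeta\omega|_n)\ge\Ex\phi_l-C$ by Lemma~\ref{lem:proj}(i), where $\Ex\phi_l$ is the mean over all left-infinite words. Summing \eqref{eq:uniform} over $k$ and using \eqref{eq:tele}, we get
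\[
\liminf_{K\to\infty}\frac{m_K}{K}\ge\frac{m_l+c\,\Ex\phi_l-C}{l}.
\]
Hence $m_l/l$ has a limit $\gamma$, and $\Ex\phi_l=o(l)$. This proves the first claim. For the rest of the proof, assume that $\gamma<1$.

\emph{Step 2: growth under convolution.} We claim that for each $\eps>0$ there is $\delta>0$ such that, for large $l$, all $\zeta$, and all probability measures $\nu$ on $[0,1]$,
\[
H_l(\nu)\ge\eps l\quad\Longrightarrow\quad H_l(\nu*\theta_\zeta)\ge(\gamma+\delta)l.
\]
Take $\eps'$ small in terms of $\eps$ and $1-\gamma$. By \eqref{eq:uniform}, there is $m$ such that $H_{k,m}(\theta_\zeta)\ge(\gamma-\eps')m$ for all $k\ge0$ and all $\zeta$. Let $\delta'$ be given by the inverse theorem, and put $\delta=\min\{\eps',\delta'/2\}$. Suppose that $H_l(\nu*\theta_\zeta)<(\gamma+\delta)l$. Since $H_l(\theta_\zeta)\ge m_l$, the inverse theorem gives sets $I$ and $J$ as in \eqref{eq:inverse}. Since $H_l(\theta_\zeta)\le H_l(\nu*\theta_\zeta)+O(1)$, \eqref{eq:tele} gives
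\[
(1-2\eps')\#I+(\gamma-\eps')(l-\#I)\le(\gamma+\eps')l+O(m).
\]
Thus $(1-\gamma-\eps')\#I\le2\eps'l+O(m)$. Another application of \eqref{eq:tele} gives $H_l(\nu)\le\#I+3\eps'l+O(m)<\eps l$, which proves the claim.

Now let $\nu$ be any finitely supported probability measure, and split it into its normalized restrictions to unit dyadic intervals. The convolution of each piece with $\theta_\zeta$ has $H_l\ge m_l-C$. The pieces with $H_l\ge\eps l$ have total weight at least $H_{0,l}(\nu)/l-\eps$. So concavity gives, for large $l$,
\begin{equation}\label{eq:growth}
H_{0,l}(\nu*\theta_\zeta)\ge\gamma l+\delta(H_{0,l}(\nu)-2\eps l).
\end{equation}

\emph{Step 3: the convolution structure.} Put $A=\log(1/a_-)$ and suppose that $\gamma A<\log M$. Take $q>A$ as in Lemma~\ref{lem:ES} and $\eps>0$ with $3q\eps<\log M-\gamma A$. Take $\delta$ from Step~2, and then fix $l$ large and $L$ with $\kappa^L\le2^{-l}$.

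Fix $\zeta$ and a large $n$. The random variable $Z=\Pi_\zeta(\pi(\uuu\tau))$ has law $\theta_\zeta$. Classify the words $\uuu\in\WW^n$ by their last $L$ letters, the sign of $\lambda(\zeta,\uuu)$, and the integer $\lfloor2^l\log|\lambda(\zeta,\uuu)|\rfloor$. There are $O_l(n)$ classes. Let $\CC$ be the class of $\uuu$ and let $\uuu_\CC$ be a fixed representative of it. Choose $k_0=An+O(1)$ so that $|\lambda(\zeta,\uuu)|>2^{-k_0}$ always holds.

For $k\ge k_0$, write $\tau=\vvv\tau'$, where $\vvv$ is the shortest prefix for which $r=\lambda(\zeta,\uuu_\CC\vvv)$ satisfies $|r|\le2^{-k}$. Then $|r|$ is comparable to $2^{-k}$, and Lemma~\ref{lem:proj} gives
\[
Z=Y+r\,\Pi_{\zeta\uuu_\CC\vvv}(\pi(\tau'))+O(2^{-k-l}),\qquad\text{where }Y=\Pi_\zeta(F_{\uuu\vvv}(x_0)).
\]
Given $(\CC,\vvv)$, the two main terms are independent, and the law of the second is a scaled copy of $\theta_{\zeta\uuu_\CC\vvv}$. Given $(\CC,\tau)$, the second term is constant and $Y$ has the same law as given $(\CC,\vvv)$. Thus $H_{k,l}(Y\,|\,\CC,\vvv)=H_{k,l}(Z\,|\,\CC,\tau)+O(1)$, where conditional entropy means the average entropy of the conditional laws. The error terms do not depend on $l$. So, if $l$ was chosen large enough, concavity and \eqref{eq:growth} give
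\[
H_{k,l}(Z)\ge\gamma l+\delta\bigl(H_{k,l}(Z\,|\,\CC,\tau)-3\eps l\bigr).
\]
Summing over $k_0\le k<qn$ and using \eqref{eq:tele}, we obtain
\[
H_{qn}(Z)-H_{k_0}(Z)\ge\gamma(qn-k_0)+\delta\bigl(H_{qn}(Z\,|\,\tau)-H_{k_0}(Z)-3\eps qn\bigr)-O_l(\log n).
\]
Average over $\zeta$, divide by $n$, and let $n\to\infty$. By Lemma~\ref{lem:ES}, $\Ex H_{qn}(Z\,|\,\tau)/n\to\log M$. Together with Step~1, this yields $0\ge\delta(\log M-\gamma A-3\eps q)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:2}]
The first claim was proved after \eqref{eq:sep}. For the second, assume also that the parameter is as in Lemma~\ref{lem:ES}. Fix $\eta>0$ and a large $m$. For $\uuu\in\WW^m$, put $y(\zeta,\uuu)=\Pi_\zeta(F_\uuu(x_0))$. There is $C_1$, independent of $m$, such that $|\Pi_\zeta(\pi(\uuu\tau))-y(\zeta,\uuu)|\le C_1a_+^m$. Let $\NN(\zeta,\uuu)$ be the number of words $\uuu'\in\WW^m$ with $|y(\zeta,\uuu')-y(\zeta,\uuu)|\le4C_1a_+^m$. For every $z\in\R$,
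\begin{equation}\label{eq:weights}
\sum_{\uuu\,:\,|y(\zeta,\uuu)-z|\le2C_1a_+^m}\frac1{\NN(\zeta,\uuu)}\le1.
\end{equation}
Moreover, $M^{-m}\NN(\zeta,\uuu)$ is at most the $\theta_\zeta$-measure of the closed ball of radius $6C_1a_+^m$ around $\Pi_\zeta(\pi(\uuu\tau))$. Choose $l$ with $2^{-l}$ comparable to $a_+^m$. Such a ball meets boundedly many dyadic intervals of length $2^{-l}$, so Jensen's inequality gives
\[
\Ex\log\NN\le m\log M-\Ex H_l(\theta_\zeta)+C\le m\beta,\qquad\text{where }\beta=\log M-\gamma\log(1/a_+)+\eta,
\]
provided that $m$ is large.

Write $\omega=\uuu_1\uuu_2\cdots$ in blocks of length $m$. By the theorems of Birkhoff and Egorov, we can fix $\zeta$ and a set $G\subset\WW^\N$ of positive measure on which
\[
\frac1k\sum_{j=1}^k\log\NN(\zeta\uuu_1\cdots\uuu_{j-1},\uuu_j)\to\Ex\log\NN
\]
uniformly. Fix $\omega\in G$ satisfying \eqref{eq:sep}. For large $k$, put
\[
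r=cb^{mk},\qquad k_1=\lfloor(1-\eta)k\rfloor,\qquad k_2=\lfloor k\log b/\log a_-\rfloor\ge k,
\]
where $c$ is small. Consider the words $\omega'=\uuu_1'\uuu_2'\cdots\in G$ with $|\pi(\omega')-\pi(\omega)|\le r$. They share the first $k_1$ blocks with $\omega$. For $j\le k_2$, put $\vvv=\uuu_1'\cdots\uuu_{j-1}'$ and
\[
z=\frac{\Pi_\zeta(\pi(\omega))-\Pi_\zeta(F_\vvv(x_0))}{\lambda(\zeta,\vvv)},
\]
which depends on $\omega'$ only through $\vvv$. By \eqref{eq:sim},
\[
|y(\zeta\vvv,\uuu_j')-z|\le C_1a_+^m+Cra_-^{-m(j-1)}\le2C_1a_+^m.
\]
Iterating \eqref{eq:weights}, we see that the sum of $\prod_{j=k_1+1}^{k_2}\NN(\zeta\uuu'_1\cdots\uuu'_{j-1},\uuu_j')^{-1}$ over all prefixes $\uuu_1'\cdots\uuu_{k_2}'$ that occur is at most one. Since $\omega'\in G$, each summand is at least $2^{-m\beta(k_2-k_1)-o(k)}$. Therefore
\[
\PP(G\cap\pi^{-1}(B(\pi(\omega),r)))\le M^{-mk_2}2^{m\beta(k_2-k_1)+o(k)}.
\]
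This bounds the lower local dimension of $\pi_*(\PP|_G)$, and hence $\dimh(X_\ttt)$, from below. Letting $\eta\to0$, we get
\[
\dimh(X_\ttt)\ge\frac{\log M}{\log(1/b)}+\gamma\Bigl(\frac{\log a_+}{\log a_-}-\frac{\log a_+}{\log b}\Bigr).
\]
Lemma~\ref{lem:entropy} completes the proof.
\end{proof}

\subsection{Exceptional words}
In this subsection, the maps are analytic and not all affine. Note that the fixed point of $F_i^\ttt$ depends only on $t_i$, and does so through a diffeomorphism. We begin with three lemmas.

\begin{lemma}\label{lem:normal}
Let $G=F_\iii^\ttt$, where $\iii$ is a non-empty finite word, and let $p$ be its fixed point. Suppose that $G$ preserves infinitely many analytic line fields on $U$, or infinitely many germs of regular analytic curves at $p$. Then there are $\lambda\in\R$, an integer $m\ge1$, and an analytic embedding $(\xi,\eta)\colon U\to\R^2$ such that
\[
\xi\circ G=\lambda\xi,\qquad\eta\circ G=\lambda^m\eta.
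\]
The invariant germs are those of $\{\eta=c\xi^m\}$, $c\in\R$, and $\{\xi=0\}$. The invariant fields are $\ker(\mathrm d\eta-c\xi^{m-1}\mathrm d\xi)$, $c\in\R$, and $\ker\mathrm d\xi$.
\end{lemma}

\begin{proof}
The eigenvalues $\lambda,\lambda'$ of $DG(p)$ are real; say $|\lambda|\ge|\lambda'|$. By the Poincar\'e--Dulac theorem \cite[\S25]{Arn}, there are local analytic coordinates in which $G(\xi,\eta)=(\lambda\xi,\lambda'\eta+\epsilon\xi^m)$, where $m\ge1$, and $\epsilon=0$ unless $\lambda'=\lambda^m$.

A graph $\eta=\phi(\xi)$ is invariant exactly when $\phi(\lambda\xi)=\lambda'\phi(\xi)+\epsilon\xi^m$. This forces $\epsilon=0$, and non-zero solutions exist only if $\lambda'$ is a power $\lambda^m$, in which case $\phi=c\xi^m$. An invariant graph $\xi=\phi(\eta)$ with $\phi'(0)=0$ has $\phi=0$, since $(\lambda')^k\ne\lambda$ for $k\ge2$.

An invariant field has an invariant leaf through $p$. So if it is not vertical at $p$, then $\epsilon=0$ and its slope $s$ satisfies $s\circ G=(\lambda'/\lambda)s$. The monomials $\xi^i\eta^j$ occurring in $s$ satisfy $\lambda^{i+1}(\lambda')^{j-1}=1$, which means that $j=0$ and $\lambda'=\lambda^{i+1}$. If the field is vertical at $p$, its inverse slope $s'$ satisfies $s'\circ G=rs'$ with $|r(p)|\ge1$. Since $s'$ decays exponentially along orbits, $s'=0$.

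Thus either hypothesis forces $\epsilon=0$ and $\lambda'=\lambda^m$. The functional equations extend $(\xi,\eta)$ to an embedding of $U$.
\end{proof}

We call the family of invariant fields in Lemma~\ref{lem:normal} the \emph{pencil} of $G$. Where $\xi\ne0$, the value of a member at a point is a M\"obius function of the parameter $c\in\R\cup\{\infty\}$.

\begin{lemma}\label{lem:curve}
For a dense set of $\ttt\in T$, no non-zero analytic function on $U$ vanishes on $X_\ttt$.
\end{lemma}

\begin{proof}
Suppose that such a function $\psi$ exists for every $\ttt$ in a product of balls. We may assume that the fixed points $p$ of $F_1^\ttt$ and $q$ of $F_2^\ttt$ are distinct there. Replacing $\psi$ by a suitable partial derivative, we may assume that $D\psi\ne0$ at some point of $X_\ttt$. Composing with a suitable $F_\iii^\ttt$, we may assume that $D\psi\ne0$ on all of $X_\ttt$. So $X_\ttt$ lies on a regular analytic curve. The germ of this curve at $p$ is $F_1^\ttt$-invariant, because it and its image both contain the points $(F_1^\ttt)^n(q)$ for large $n$. Similarly, the germ at $q$ of any regular analytic curve containing $X_\ttt$ is $F_2^\ttt$-invariant.

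Fix $t_1$. As $t_2$ varies, $q$ fills an open set, whereas the points whose orbits eventually lie on a given germ form a null set. So $F_1^\ttt$ has infinitely many invariant germs, and Lemma~\ref{lem:normal} applies. If $\xi(q)\ne0$, then $X_\ttt$ lies on the curve $\{\eta=c\xi^m\}$ through $q$, since a high iterate of $F_1^\ttt$ maps it into the germ. Hence $\ker(\xi\,\mathrm d\eta-m\eta\,\mathrm d\xi)$ is an eigenline of $DF_2$ at all points $q$ of an open set. By analyticity, this holds on $U\setminus\{p\}$.

Every line is a limit of these kernels as the base point tends to $p$. So $DF_2(p)$ is scalar. As $p$ ranges over an open set, $DF_2$ is scalar everywhere, and hence $F_2$ is affine. The same argument applies to every index, contrary to our assumption.
\end{proof}

A line field is \emph{constant along} a direction $v$ if its derivative in that direction vanishes identically. A non-constant field has at most one such direction.

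\begin{lemma}\label{lem:pencil}
Suppose that, for infinitely many directions, a given pencil has a non-constant member which is constant along that direction. Then, in suitable linear coordinates, the pencil consists of the vertical field and the fields of slope $\ell_0+c\ell_1$, $c\in\R$, where $\ell_0$ and $\ell_1$ are affine functions with linearly independent gradients.
\end{lemma}

\begin{proof}
By analyticity, it suffices to work in a small ball on which $\xi\ne0$. Write $z=(x,y)$. For a fixed line, let $c(z)$ be the parameter of the member which equals this line at $z$. Since $c(z)$ is a M\"obius function of the line, these functions are the solutions of a Riccati system
\[
c_x=P(z,c),\qquad c_y=R(z,c),
\]
where $P$ and $R$ are polynomials in $c$ of degree at most two. The member with parameter $c$ is constant along $v$ exactly when $v_1P(\cdot,c)+v_2R(\cdot,c)\equiv0$. So $P(z,c)R(z',c)=P(z',c)R(z,c)$ for infinitely many $c$, and hence for all $c$. Thus $(P,R)=h(z,c)(P_0(c),R_0(c))$, where $P_0$ and $R_0$ are coprime polynomials and $h\not\equiv0$ is polynomial in $c$. The ratio $P_0/R_0$ is non-constant because the directions vary. The identity $c_{xy}=c_{yx}$ reads
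\[
P_0(h_y-h^2R_0')=R_0(h_x-h^2P_0').
\]
If $\deg P_0=2$, then $h$ is independent of $c$, and $P_0$ divides $h_x-h^2P_0'$. This is impossible, as the latter has degree one where $h\ne0$. Likewise $\deg R_0\ne2$.

After a linear change of coordinates, we therefore have $(P_0,R_0)=(c,1)$ and $h=f+gc$, where
\[
f_x=f^2,\qquad g_y=-g^2,\qquad g_x-f_y=2fg.
\]
Put $W=f_y+fg=g_x-fg$. Differentiation gives $W_x=3fW$ and $W_y=-3gW$, and then $0=W_{xy}-W_{yx}=6W^2$. So $W=0$, which implies $f\nabla g=g\nabla f$. Thus $-f/g\in\R\cup\{\infty\}$ is constant, and the member with this parameter is a constant field.

Choose new linear coordinates in which this member is vertical, and a new parameter in which it is $c=\infty$. The other members have slopes $\ell_0+c\ell_1$ for some functions $\ell_0,\ell_1$. By the above, the direction along which a member is constant is a non-constant M\"obius function of $c$. So $\nabla\ell_0+c\nabla\ell_1$ is parallel to $n_0+cn_1$ for fixed independent vectors $n_0,n_1$. Comparing coefficients gives $\nabla\ell_0=\phi n_0$ and $\nabla\ell_1=\phi n_1$ with the same function $\phi$. Then $\phi$ depends only on $n_0\cdot z$, and also only on $n_1\cdot z$, so it is a non-zero constant.
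\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:3}]
Fix $\www$ and a product of balls $\Omega=\Omega_1\times\cdots\times\Omega_N$ on which $\www$ is proximal. Suppose that $\www$ is exceptional on a subset of $\Omega$ of positive measure. By countability, it suffices to show that the fields $E_\aaa^\www$ form a constant web for every $\ttt\in\Omega$.

\emph{Step 1: there are at most two fields.} The fields $E_\aaa^\www$ have analytic angle functions on the convex set $\Omega\times U$. For three of them, let $\psi(\ttt,x)$ be the product of the sines of the three differences of angles. For each $\iii\in\Sigma_*$, the analytic function $\ttt\mapsto\psi(\ttt,\pi_\ttt(\iii\www^\infty))$ vanishes on a set of positive measure by Lemma~\ref{lem:Q}(ii), and hence on $\Omega$. So $\psi(\ttt,\cdot)$ vanishes on $X_\ttt$ for all $\ttt\in\Omega$, and Lemma~\ref{lem:curve} gives $\psi\equiv0$.

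Therefore the fields $E_\aaa^\www$, regarded as fields on $\Omega\times U$, form a set $\EE$ with one or two elements. Each pull-back $(F_i^\ttt)^*$ maps $\EE$ into itself, injectively by analyticity, so it permutes $\EE$. In particular, each field is invariant under $G_i=(F_i^\ttt)^2$. Let $\vartheta=(\vartheta_E)_{E\in\EE}$ be the tuple of angles. It remains to show that $\vartheta$ is independent of $x$.

Suppose that it is not. After shrinking $\Omega$, there is a vector $u$ such that the spatial derivative $\partial_u\vartheta(\ttt,\cdot)$ is not identically zero for any $\ttt\in\Omega$. If there are two fields, we may also assume that they are distinct for every $\ttt\in\Omega$.

\emph{Step 2: varying the parameters.} For $v\in\R^2$, let $S^{j,v}$ be the derivative of $\vartheta$ with respect to $t_j$ in the direction $v$. At a fixed parameter, it is a tuple of analytic functions on $U$. Let $r_{i,E}(x)\ne0$ be the derivative of the action of $DF_i(x)$ on angles at the line $(F_i^\ttt)^*E(x)$. Define an injective linear operator $L_i$ on such tuples by
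\[
(L_iS)_{(F_i^\ttt)^*E}=\frac{S_E\circ F_i^\ttt}{r_{i,E}}.
\]
The matrix $DF_i(x)$ does not depend on $\ttt$, and it maps $(F_i^\ttt)^*E(x)$ to $E(F_i(x)+t_i)$. Differentiating this relation gives
\begin{equation}\label{eq:var}
L_i(S^{j,v}+\delta_{ij}\partial_v\vartheta)=S^{j,v},
\end{equation}
where $\delta_{ij}$ is the Kronecker delta. Put $S^j=S^{j,u}$. If $\sum_jc_jS^j=0$, then \eqref{eq:var} gives $L_i(c_i\partial_u\vartheta)=0$, so $c_i=0$. Thus $S^1,\ldots,S^N$ are linearly independent.

In particular, the fields vary with every $t_j$, so Lemma~\ref{lem:normal} applies to every $G_i$. Relabel the maps so that $(F_1^\ttt)^*$ interchanges the fields if there are two. For fixed $t_1$, the whole tuple $\vartheta$ is then determined by the parameter of $E^\www$ in the pencil of $G_1$. Hence the tuples $S^{j,v}$ with $j\ne1$ span a space of dimension at most one. This is a contradiction if $N\ge3$.

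So let $N=2$. The linear map $v\mapsto S^{2,v}$ has a non-trivial kernel. By \eqref{eq:var}, there is a direction $v(\ttt)$ along which all the fields are constant. It is unique, and it depends continuously on $\ttt$.

\emph{Step 3: there is a line $V$ fixed by all the matrices $DF_i(x)$.} Suppose first that $v(\ttt)$ is constant, and take it to be vertical. Then $\vartheta$, $S^1$, and $S^2$ depend only on the first coordinate. Suppose that $S_E^1$ and $S_E^2$ are linearly independent for some $E\in\EE$. Their ratio is then a non-constant meromorphic function of the first coordinate. By \eqref{eq:var}, it equals $\phi_i\circ F_i^\ttt$, where $\phi_i$ also depends only on the first coordinate. So both maps preserve the vertical direction, as required.

Otherwise there are two fields, since $S^1$ and $S^2$ are independent. List $E^\www$ first, and write $S^2=S'+S''$, where $S'$ has only a first component and $S''$ only a second. By \eqref{eq:var}, $L_1$ interchanges $S'$ and $S''$. So both are non-zero, and they span the same space $\mathcal S$ as $S^1$ and $S^2$. Hence $\partial_u\vartheta=L_1^{-1}S^1-S^1$ is a multiple of $S'-S''$. By \eqref{eq:var} again, both $L_i$ are bijections of $\mathcal S$, and $L_i^{-1}-I$ maps $\mathcal S$ into $\R(S'-S'')$. The same holds for the composition $L_\www$ of these operators which corresponds to $F_\www^\ttt$. As $L_\www$ preserves each component, $L_\www S'=S'$. The first component of $S'$ therefore satisfies $S'\circ F_\www^\ttt=rS'$. At the fixed point of $F_\www^\ttt$ we have $|r|>1$, because $E^\www$ is the strong stable field. Iterating gives $S'=0$, so this case does not occur.

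Suppose next that $v(\ttt)$ is not constant. Then there are an index $i$ and a value of $t_i$ for which it takes infinitely many values as the other parameter varies. Lemma~\ref{lem:pencil} applies to the pencil of $G_i$; let $V$ be its constant member. Distinct non-constant members are constant along distinct directions. So if there were two fields, they would be $V$ and $F_1^*V$, neither of which depends on the remaining parameter. Hence there is only one field. It has slope $\ell_c=\ell_0+c\ell_1$, where $c$ takes infinitely many values.

A translation changes $\ell_c$ by a constant. So, for $k\in\{1,2\}$ and infinitely many $c$, the expression
\[
DF_k(z)\cdot\ell_c(z)-\ell_c(F_k(z))
\]
is independent of $z$, where the dot is the M\"obius action on slopes. The expression is rational in $c$, so we may divide by $c$ and let $c\to\infty$. This shows that $\ell_1\circ F_k$ is constant on the open set where $DF_k(z)V\ne V$. That set is therefore empty.

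\emph{Step 4: the contradiction.} For $\ttt\in\Omega$, the line $V$ is an eigenline of the derivative of $F_\www^\ttt$ at its fixed point $p$. If $V\ne e$, then $Q(x)V\subset V\cap e=\{0\}$, so all the fields equal $V$, contrary to our assumption. Thus $V=e$. By invariance and continuity, no field in $\EE$ takes the value $V$ anywhere, since this would force $E^\www(p)=V$.

Let $\beta_i(x)$ be the eigenvalue of $DF_i(x)$ on $V$, and $\gamma_i(x)$ the other eigenvalue. Both are analytic in $x$. At the fixed point of $G_i$, all members of its pencil but one are eigenlines for the eigenvalue $\lambda$ of Lemma~\ref{lem:normal}. Infinitely many members occur as fields in $\EE$, and these differ from $V$. So $V$ is an eigenline for $\lambda^m$; that is, $\beta_i^2=\gamma_i^{2m}$ at this fixed point. The fixed points fill an open set, so one value of $m$ works on a set of positive measure, and hence on $U$. Thus $|\beta_i|\le|\gamma_i|$ on $U$ for $i\in\{1,2\}$. This contradicts the fact that $V=e$ belongs to the eigenvalue of $DF_\www^\ttt(p)$ of strictly larger modulus.
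\end{proof}

\section{Verifying the examples}

\subsection{The first example}

\begin{proof}[Proof of Theorem~\ref{thm:ex1}]
Write $F_1(x)=F_2(x)=a(x)x$ and $DF_1(x)=a(x)B(x)$. The matrix $B(x)$ is symmetric and is the identity on $x^\perp$. For $0<|x|\le1$, it multiplies $x$ by
\[
\frac{1-|x|^2/2}{1-|x|^2/6}\in(0,1).
\]
The map is a diffeomorphism on $B(0,\sqrt2)$, so \ref{G1} and \ref{G2} hold with $\rho=1/3$. In particular, $s_0=s_0(\ttt)\le\log2/\log3<1$.

The plane $V$ spanned by $t_1$ and $t_2$ is invariant, so it contains $X_\ttt$. For $x\in V\cap\overline U$, write $DF_\iii^\ttt(x)=a_\iii(x)B_\iii(x)$, where $a_\iii$ and $B_\iii$ are the products of $a$ and $B$ along the orbit. The matrix $B_\iii(x)$ has norm at most one and is the identity on $V^\perp\ne\{0\}$. Hence $\|DF_\iii^\ttt(x)\|=a_\iii(x)$. So the H\"older potential $s_0\phi$, where $\phi(\iii)=\log a(\pi_\ttt(\sigma\iii))$, has topological pressure zero.

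Let $s_1\le s_0$ be the root of the subadditive pressure of the system restricted to $V$. Applying \eqref{eq:FS} in $V$ gives $\udimm(X_\ttt)\le s_1$, and an ergodic $\mu$ such that
\[
h(\mu)=s_1\Bigl(\beta-\int\phi\dd\mu\Bigr),\qquad\beta=-\inf_n\frac1n\int\log\bigl\|B_{\iii|_n}(\pi_\ttt(\sigma^n\iii))|_V\bigr\|\dd\mu(\iii)\ge0.
\]
Suppose that $s_1=s_0$. By the variational principle, $\beta=0$ and $\mu$ is an equilibrium state of $s_0\phi$. It is therefore a Gibbs measure and has full support \cite[Theorem~1.22]{Bow}. For $n=2$, the integrand above is continuous and non-positive, so it must vanish identically.

Take $\iii=12111\cdots$. The fixed point $p$ of $F_1^\ttt$ is a non-zero multiple of $t_1$, so $p$ and $p'=a(p)p+t_2$ span $V$. The vanishing of the integrand means that $B(p')B(p)$ preserves the length of a unit vector of $V$. Such a vector must be orthogonal to both $p$ and $p'$, which is impossible. Thus $s_1<s_0$.
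\end{proof}

\subsection{The second example}
Here the first coordinate records the symbolic address. We let the contraction of the other coordinates depend on this address in such a way that the contributions of the translations telescope.

\begin{proof}[Proof of Theorem~\ref{thm:ex2}]
Let $\lambda=1/6$ and define $\kappa$ by $N\lambda^{d-1}\kappa^s=1$. Choose $N$ so large that $N\kappa<1/36$ and $\log N/\log(1/\kappa)<s+\eps/2$. Then choose $L$ with
\[
\frac{N\log(L+1)}{L\log6}<\frac\eps2.
\]
Take maps $f_i(x)=\kappa x+x_i$ which send $[0,1]$ to pairwise disjoint subintervals of $(0,1)$.

For $\iii\in\Sigma$, let $r(\iii)=\inf\{r\ge1:i_{1+r}=i_1\}$ and put
\[
\psi(\iii)=\begin{cases}1-\lambda^{r(\iii)},&\text{if }r(\iii)\le L,\\ 1,&\text{otherwise.}\end{cases}
\]
This function depends only on $\iii|_{L+1}$ and takes at most $L+1$ values, all in $[5/6,1]$. The intervals $f_{\jjj|_{L+1}}([0,1])$ are pairwise disjoint. So there are $C^\infty$ functions $a_i\colon\R\to[5/36,1/5]$ such that, for every $\jjj\in\Sigma$,
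\[
a_i=\lambda\frac{\psi(\jjj)}{\psi(i\jjj)}\qquad\text{on a neighbourhood of }f_{\jjj|_{L+1}}([0,1]).
\]
Let $F_i(x,y)=(f_i(x),a_i(x)y)$ and $U=(0,1)\times B(0,\eta)$, where $\eta\max_i\max_{[0,1]}|a_i'|<1/5$. Then \ref{G1} and \ref{G2} hold, and $0\in T$.

Write $t_i=(v_i,w_i)\in\R\times\R^{d-1}$ and $\pi_\ttt=(\pi^1_\ttt,\pi^2_\ttt)$. For all sufficiently small $\ttt$, the first-level intervals remain disjoint, and each $\pi_\ttt^1(\jjj)$ lies in the corresponding neighbourhood above. Therefore
\[
DF_{\iii|_n}^\ttt(\pi_\ttt(\sigma^n\iii))=\begin{pmatrix}\kappa^n&0\\ 0&\lambda^n\dfrac{\psi(\sigma^n\iii)}{\psi(\iii)}I\end{pmatrix},
\]
and so $s_0(\ttt)=d-1+s$.

Next, $\psi(\iii)\pi_\ttt^2(\iii)=\psi(\iii)w_{i_1}+\lambda\psi(\sigma\iii)\pi_\ttt^2(\sigma\iii)$, and hence
\[
\psi(\iii)\pi_\ttt^2(\iii)=\sum_{k=1}^\infty\lambda^{k-1}\psi(\sigma^{k-1}\iii)w_{i_k}.
\]
If the symbol $i_k$ next occurs at a position $k'\le k+L$, then the $k$th term is $(\lambda^{k-1}-\lambda^{k'-1})w_{i_k}$. Otherwise it is $\lambda^{k-1}w_{i_k}$. The sum therefore telescopes to
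\[
\psi(\iii)\pi_\ttt^2(\iii)=\sum_{k\in Z(\iii)}\lambda^{k-1}w_{i_k},
\]
where $Z(\iii)$ is the set of positions whose symbol does not occur in the preceding $L$ positions. In any block of $L$ consecutive positions, each symbol contributes to this sum at most once. So the part of the sum with $k\le nL$ takes at most $(L+1)^{Nn}$ values as $\iii$ varies. Thus $\pi_\ttt^2(\Sigma)$ is covered by $(L+1)^{Nn+1}$ balls of radius $C\lambda^{nL}$. Since $X_\ttt\subset\pi_\ttt^1(\Sigma)\times\pi_\ttt^2(\Sigma)$, we conclude that
\[
\udimm(X_\ttt)\le\frac{\log N}{\log(1/\kappa)}+\frac{N\log(L+1)}{L\log6}<s+\eps.\qedhere
\]
\end{proof}

\end{document}
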